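\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\re}{Re}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\tg}{\tilde g}
\newcommand{\tom}{\tilde\omega}
\newcommand{\ph}{\varphi}

\begin{document}

\title{The Morse index of conformally K\"ahler, Einstein metrics}
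\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Morse index of all conformally K\"ahler Einstein $4$-manifolds which are either compact with positive scalar curvature, or Ricci-flat and ALF. It equals $b_2^-$ in the compact case, and $b_2$ in the non-K\"ahler ALF case. Thus the Page, Kerr and Taub-bolt metrics have exactly one negative mode, and the Chen-LeBrun-Weber and Chen-Teo metrics have exactly two.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(M^4,g)$ be Einstein, $\Ric=\lambda g$. On transverse traceless (TT) tensors, the second variation of the Hilbert-Einstein functional is a negative multiple of
\[
Q(h)=\int_M\langle Lh,h\rangle\,dv_g,\qquad L=\tfrac12\nabla^*\nabla-\mathring R=\tfrac12(\Delta_L-2\lambda),
\]
where $\Delta_L$ is the Lichnerowicz Laplacian. The \emph{index} $\ind(g)$ is the number of negative eigenvalues of $L$ on square integrable TT tensors, counted with multiplicity. The metric is \emph{unstable} if $\ind(g)>0$. In physics, $\ind(g)$ is the number of \emph{negative modes}, and its exact value enters the phase of the gravitational path integral.

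Biquard and Ozuch \cite{BO} proved that conformally K\"ahler Einstein metrics which are not half conformally flat are unstable, in the compact case with $\lambda>0$ and for the known ALF examples. Ozuch then proved instability for all ALF Ricci-flat metrics with a bounded Killing field which are not locally hyperK\"ahler \cite{Oz1}, and for a family of Einstein metrics on $\#k(\mathbb S^2\times\mathbb S^2)$ \cite{Oz2}. These results exhibit destabilizing tensors, so they bound the index from below. They leave open the following.

\begin{ques}
How many negative modes do these metrics have?
\end{ques}

For K\"ahler-Einstein metrics the answer is classical, see \cite[Chapter 12]{Bes}. For the Schwarzschild metric, Gross, Perry and Yaffe \cite{GPY} found a single negative mode by separation of variables. For the Page metric, numerical computations in a symmetric sector find one negative mode \cite{HKSW}, and it is conjectured in \cite{ST} that there is no other. We answer the question for the whole conformally K\"ahler class.

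\begin{mthm}\label{main}
Let $(M^4,g)$ be a connected Einstein manifold which is conformal to a K\"ahler metric, with the complex orientation.
\begin{enumerate}
\item If $M$ is compact and $\lambda>0$, then
\[ \ind(g)=b_2^-(M). \]
The corresponding eigenvalues of $\Delta_L$ are all smaller than $\frac43\lambda$. If $g$ is not K\"ahler, then $\Delta_L$ has no eigenvalue in $[\frac43\lambda,2\lambda]$ on TT tensors.
\item If $(M,g)$ is Ricci-flat and ALF, with $W_+\not\equiv0$, then
\[ \ind(g)=b_2(M). \]
\end{enumerate}
\end{mthm}

So the index is $1$ for the Page metric, as conjectured, and for all Kerr and Taub-bolt metrics. It is $2$ for the Chen-LeBrun-Weber metric and for all Chen-Teo metrics. No symmetry is imposed on the perturbations. The spectral gap in (1) also shows that the Page and Chen-LeBrun-Weber metrics are strict local minima of the Weyl functional (Corollary \ref{weyl}).

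The lower bounds come from the tensors of \cite{BO}, one for each $L^2$ harmonic anti-selfdual form. Our contribution is the matching upper bound. The absence of the eigenvalue $2\lambda$ is infinitesimal rigidity, which we recover along the way: for this see Andersson-Araneda \cite{AA}, and Li-Sun \cite{LS} for torus-invariant deformations. We do not remove the conformally K\"ahler hypothesis. In particular we do not know whether every compact Einstein $4$-manifold with $\lambda>0$ and indefinite intersection form is unstable.

The proof has three ingredients. The first is a linearized Moser argument, which makes a deformation preserve the K\"ahler form. The second is an identity, valid on every Einstein $4$-manifold, for the conformally invariant operator of Delay \cite{Del} and Biquard-Ozuch. It is in the spirit of the chiral approach to rigidity of Fine-Krasnov-Singer \cite{FKS}, and gives the upper bound when $\lambda=0$. The third, needed when $\lambda>0$, is a pair of weighted Weitzenb\"ock formulas for the K\"ahler metric.

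The first two ingredients are in Section \ref{s1}. Section \ref{s2} is devoted to compact manifolds and Section \ref{s3} to ALF manifolds.

\section{The conformally invariant form}\label{s1}

Let $(M^4,g)$ be oriented and Einstein. We use orthonormal frames and sum over repeated indices. Our convention is $[\nabla_i,\nabla_k]\theta_l=R_{iklm}\theta_m$, so that $(\mathring Rh)_{ij}=R_{ikjl}h_{kl}$. The Hodge Laplacian $\Delta$ is nonnegative, and $\delta_0^*\theta$ is the trace-free symmetric part of $\nabla\theta$. We recall the standard formulas
\begin{equation}\label{comm}
L\delta_0^*=\delta_0^*(\tfrac12\Delta-\lambda),\qquad \delta\delta_0^*=\tfrac12\Delta-\lambda+\tfrac14d\delta .
\end{equation}

Write $W=W_+$. At a point, choose complex structures $I_1,I_2,I_3\in\Lambda_+$ diagonalizing $W$, with eigenvalues $w_a$, so that $W_{ikjl}=\frac12\sum w_a(I_a)_{ik}(I_a)_{jl}$. Any $2$-tensor $S$, symmetric or not, is uniquely written $S=S_0+\sum S_aI_a$ with $S_0,S_a\in\mathbb R\oplus\Lambda_-$. Put $(WS)_{ij}=W_{ikjl}S_{kl}$. Since $\sum w_a=0$, we have
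\begin{equation}\label{Waction}
WS=-\tfrac12\sum w_aI_aSI_a=\sum w_aS_aI_a .
\end{equation}

For a trace-free symmetric tensor $h$, let $F_{ikl}=\nabla_ih_{kl}-\nabla_kh_{il}$. Let $F^\pm$ be its selfdual and anti-selfdual parts in $(i,k)$, and let $Th$ be the trace-free part of $F^+$, a section of $S_+^3S_-$. On $\Lambda^2\otimes T^*M$ we use the norm $|F|^2=\frac12F_{ikl}F_{ikl}$. The trace of $F^+$ is $\frac12\delta h$, whence
\begin{equation}\label{Tnorm}
|Th|^2=|F^+|^2-\tfrac16|\delta h|^2 .
\end{equation}
For compactly supported $h$, define
\begin{equation}\label{defP}
\cP(h)=Q(h)-\tfrac23\|\delta h\|^2+\tfrac\lambda3\|h\|^2 .
\end{equation}
It is shown in \cite[\S1]{BO} that
\begin{equation}\label{PT}
\cP(h)=\int_M |Th|^2-\langle Wh,h\rangle .
\end{equation}
In the present notation, this follows from \eqref{Tnorm}, from $\mathring R=W_++W_--\frac\lambda3$ on trace-free tensors, and from the two integrations by parts
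\begin{align*}
\|F^+\|^2+\|F^-\|^2&=\int|\nabla h|^2-|\delta h|^2+\lambda|h|^2-\langle\mathring Rh,h\rangle,\\
\|F^+\|^2-\|F^-\|^2&=\int\langle(W_+-W_-)h,h\rangle .
\end{align*}
Under $(g,h)\mapsto(\ph^2g,\ph h)$, the tensor $F$ becomes $\ph F$ plus pure trace terms. Hence $Th$ becomes $\ph Th$, and the right-hand side of \eqref{PT} is unchanged. This is the conformal invariance of \cite{Del,BO}.

For a $1$-form $\theta$, set $(W\cdot\theta)_{ikl}=W_{ikjl}\theta_j$, a section of $S_+^3S_-$.

\begin{prop}\label{square}
On any oriented Einstein $4$-manifold, for compactly supported $h$ and $\theta$,
\begin{equation}\label{star}
\cP(h)=\int_M|Th+W\cdot\theta|^2-\big\langle W(h-\nabla\theta),h-\nabla\theta\big\rangle .
\end{equation}
\end{prop}

\begin{proof}
Since $\nabla_iW_{ikjl}=0$, we have
\[
\int\langle Wh,\nabla\theta\rangle=-\int W_{ikjl}\theta_j\nabla_ih_{kl}=-\int\langle W\cdot\theta,Th\rangle
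\]
and
\[
\int\langle W\nabla\theta,\nabla\theta\rangle=-\tfrac12\int W_{ikjl}\theta_j[\nabla_i,\nabla_k]\theta_l=\tfrac12\int W_{ikjl}R_{ikml}\theta_j\theta_m=\int|W\cdot\theta|^2 .
\]
In the last step, the scalar part of $R$ does not contribute because $W$ is trace-free, and $W_-$ does not contribute because $W$ is selfdual in $(i,k)$. Now expand \eqref{star} and compare with \eqref{PT}.
\end{proof}

From now on $(M,g)$ is as in Theorem \ref{main}. In the compact case $W_+\not\equiv0$ as well, since otherwise the K\"ahler metric would be scalar-flat. We recall the structure found by Derdzi\'nski \cite{Der}, see also \cite[\S2]{BO}. After multiplication by a constant, the K\"ahler metric $(\tg,J,\tom)$ is
\[
\tg=\ph^2g,\qquad \ph=\tfrac16\Scal^{\tg},
\]
the function $\ph$ does not vanish, and $X=J\nabla^{\tg}\ph$ is a holomorphic Killing field of $\tg$, hence also a Killing field of $g$. The Yamabe equation $6\Delta|\ph|+4\lambda|\ph|=\Scal^{\tg}|\ph|^3$, evaluated at a maximum of $|\ph|$, gives $\ph>0$. (In the ALF case a maximum exists, because $|\ph|^3\le|W|\to0$.)

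We take $I_1=J$. Then $(w_1,w_2,w_3)=\ph^3(1,-\frac12,-\frac12)$. Writing $\pi S=S_1J$, we get from \eqref{Waction}
\begin{equation}\label{onepos}
\langle WS,S\rangle\le\ph^3|\pi S|^2 .
\end{equation}
If $S$ is symmetric and trace-free, then $\pi S$ is its $J$-invariant part.

Let $\cH^\pm$ be the spaces of closed $L^2$ sections of $\Lambda_\pm$. For $\beta\in\cH^-$, the destabilizing tensor of \cite{BO} is
\begin{equation}\label{BO}
h_\beta=\ph^{-3}\beta\circ\tom,\qquad\text{and it satisfies}\qquad Th_\beta=0,\quad Wh_\beta=\ph^3h_\beta .
\end{equation}
Indeed, $\ph h_\beta$ is the $\tg$-composition of $\beta$ with the parallel form $\tom$, so its image under $T^{\tg}$ only involves the divergence of $\beta$.

We will show that no instability remains among the tensors $h$ which satisfy
\begin{equation}\label{perp}
\int_M\langle h,\beta\circ\tom\rangle\,dv_g=0\qquad\text{for all }\beta\in\cH^- .
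\end{equation}
Let $\sigma_h$ be the $\Lambda_-$ component of the $2$-tensor $h_{ik}\tom_{kj}$. Then \eqref{perp} says that $\sigma_h\perp\cH^-$.

\begin{lem}\label{moser}
Let $h$ be symmetric and trace-free, and let $\alpha$ be a $1$-form with $\delta\alpha=0$ and $d_-\alpha=2\sigma_h$. Define $\theta$ by $\alpha_j=\theta_k\tom_{kj}$. Then $\pi(h-\nabla\theta)=0$. In particular $h-\delta_0^*\theta$ is $J$-anti-invariant.
\end{lem}

\begin{proof}
We have $\nabla_i\alpha_j=(\nabla_i\theta_k)\tom_{kj}+\theta_k\nabla_i\tom_{kj}$. Since $\tom$ is closed and coclosed, the last term is trace-free and its skew part is the selfdual form $\frac12\theta_k\nabla_k\tom$. So $(\nabla\theta)\tom$ and $\nabla\alpha$ have the same component in $\mathbb R\oplus\Lambda_-$. By hypothesis this is also the component of $h\tom$. Finally, the component of $S\tom$ in $\mathbb R\oplus\Lambda_-$ is $\pm\ph^2S_1$.
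\end{proof}

\section{Index of compact conformally K\"ahler metrics}\label{s2}

Let $M$ be compact and $\lambda>0$. Then \eqref{star}, \eqref{onepos} and Lemma \ref{moser} give $\cP\geq0$ under the condition \eqref{perp}. This controls the spectrum of $\Delta_L$ only below $\frac43\lambda$. To reach $2\lambda$ we use a second form on trace-free tensors,
\[
\cE(h)=Q(h)-\|\delta h\|^2=\cP(h)-\tfrac13\|\delta h\|^2-\tfrac\lambda3\|h\|^2 .
\]

\begin{lem}\label{compare}
Let $h_0$ be the TT part of a trace-free tensor $h$. Then
\[
Q(h_0)+\tfrac\lambda3\|h_0\|^2\le\cP(h)\qquad\text{and}\qquad Q(h_0)\ge\cE(h).
\]
Equality in the second inequality implies $\delta\delta h=0$.
\end{lem}

\begin{proof}
Write $h=h_0+h_1+h_2$ with $h_1=\delta_0^*\alpha$, $\delta\alpha=0$, and $h_2=\delta_0^*dU$. By \eqref{comm}, the three summands are orthogonal and their types are preserved by $L$ and $\delta_0^*\delta$. Moreover $Lh_1=\delta_0^*\delta h_1$ and $Lh_2=\frac23\delta_0^*\delta h_2-\frac\lambda3h_2$. Therefore
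\begin{align*}
\cP(h)&=Q(h_0)+\tfrac\lambda3\|h_0\|^2+\tfrac13\|\delta h_1\|^2+\tfrac\lambda3\|h_1\|^2,\\
\cE(h)&=Q(h_0)-\tfrac13\|\delta h_2\|^2-\tfrac\lambda3\|h_2\|^2 .
\end{align*}
In the case of equality $h_2=0$, and then $\delta\delta h=0$.
\end{proof}

We now compute $\cE$ on anti-invariant tensors. In the rest of this section, covariant derivatives, norms and integrals refer to $\tg$, except in $Q,\cP,\cE$ or where $g$ is indicated. Indices $a,b,c,d$ refer to a unitary frame of $T^{1,0}M$. Put $\psi=\log\ph$, $\square\ph=\ph_{a\bar a}$ and $|\partial\psi|^2=\psi_a\psi_{\bar a}$. The Einstein equation for $g=\ph^{-2}\tg$ reads $\ph_{ab}=0$ and
\begin{equation}\label{einstein}
\Ric_{a\bar b}+\frac{2\ph_{a\bar b}}{\ph}=\Big(\frac{3\ph}2+\frac{\square\ph}{\ph}\Big)\delta_{ab},\qquad
\frac{\lambda}{3\ph^2}=\frac\ph2+\square\psi-|\partial\psi|^2 .
\end{equation}

An anti-invariant symmetric tensor can be written $h=\ph^{-2}(\kappa+\bar\kappa)$, with $\kappa=(\kappa_{ab})$ a section of $S^2\Lambda^{1,0}$. We use the complex
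\[
C^\infty(M,\mathbb C)\xrightarrow{\ \cD\ }\Gamma(S^2\Lambda^{1,0})\xrightarrow{\ N\ }\Gamma(\Lambda^{2,0}\otimes\Lambda^{1,0}),
\]
where $(\cD v)_{ab}=\nabla_a\nabla_bv$ and $(N\kappa)_c=\nabla_1\kappa_{2c}-\nabla_2\kappa_{1c}$. It is familiar from the deformation theory of extremal metrics \cite{FS}. The norms are $|\kappa|^2=\sum|\kappa_{ab}|^2$ and $|Z|^2=\sum|Z_c|^2$. Finally let $\cX=-i\mathcal L_X$. This operator is formally selfadjoint for each measure $\ph^pdv_{\tg}$, and it commutes with $\cD$ and $N$.

\begin{prop}\label{weitz}
For $h=\ph^{-2}(\kappa+\bar\kappa)$ one has
\begin{equation}\label{W1}
\tfrac12\cE(h)=\int\ph^{-2}|N\kappa|^2-\ph^{-3}\langle\cX\kappa,\kappa\rangle .
\end{equation}
For every nonzero section $Z$ of $\Lambda^{2,0}\otimes\Lambda^{1,0}$ one has
\begin{equation}\label{W2}
\int\ph^3|N^*Z|^2>\int\ph^2\langle\cX Z,Z\rangle .
\end{equation}
\end{prop}

Formula \eqref{W1} reflects the moment map picture of Apostolov-Maschler \cite{AM}. Inequality \eqref{W2} is a spin $\frac32$ analogue of the positivity of the Teukolsky operator in \cite{AAD}. The proof below uses neither.

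\begin{proof}
Both computations concern a $(1,0)$-form $z=(z_a)$ with values in a Hermitian bundle. Set
\begin{gather*}
u=\nabla_1z_2-\nabla_2z_1,\qquad x=\psi_1z_2-\psi_2z_1,\qquad t=\nabla_{\bar a}z_a,\qquad y=\psi_{\bar a}z_a,\\
A=\re\langle\psi_{\bar c}\nabla_cz_a,z_a\rangle,\qquad B=\re\langle\psi_c\nabla_{\bar c}z_a,z_a\rangle,\\
C=\re\langle\psi_{\bar c}\nabla_az_c,z_a\rangle,\qquad H=\ph^{-1}\ph_{a\bar c}\langle z_c,z_a\rangle .
\end{gather*}
Pointwise,
\begin{equation}\label{pt}
|x|^2+|y|^2=|\partial\psi|^2|z|^2,\qquad\re\langle u,x\rangle=A-C .
\end{equation}
Write $\simeq_p$ for equality after integration against $\ph^pdv_{\tg}$. We have $A+B=\re\,\psi_{\bar c}\nabla_c|z|^2$ and $\psi_{a\bar c}\langle z_c,z_a\rangle=H-|y|^2$. One integration by parts therefore gives each of
\begin{equation}\label{ibp}
A+B\simeq_p-(\square\psi+p|\partial\psi|^2)|z|^2,\qquad C+H\simeq_p-\re\langle t,y\rangle+(1-p)|y|^2 .
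\end{equation}
On tensors of type $(k,0)$, the operator $\cX$ is the sum of $\ph_{\bar c}\nabla_c-\ph_c\nabla_{\bar c}$ and of the action of $\ph_{a\bar c}$ on each index.

\emph{Proof of \eqref{W1}.} Take $z=\eta:=\ph^{-1}\kappa$, viewed as a $\Lambda^{1,0}$-valued form, and $p=0$. Then $\ph h=\eta+\bar\eta$. For this tensor and the metric $\tg$, the divergence has squared norm $2|t|^2$. The $(2,0)+(0,2)$ part of $F^+$ has squared norm $2|u|^2$, and its $\tom$ part has squared norm $|t|^2$. The tensor $W^{\tg}$ acts on $\eta$ by $-\ph/2$. So \eqref{Tnorm}, \eqref{PT} and conformal invariance give
\[
\tfrac12\cP(h)=\int|u|^2+\tfrac13|t|^2+\tfrac\ph2|\eta|^2 .
\]
From $\delta^gh=\ph^4\delta^{\tg}(\ph^{-2}h)$ we get $\frac12\|\delta^g h\|_g^2=\int|t-3y|^2$. Also $\frac12\|h\|_g^2=\int\ph^{-2}|\eta|^2$. Using \eqref{einstein}, we obtain
\begin{equation}\label{E1}
\tfrac12\cE(h)=\int|u|^2+2\re\langle t,y\rangle-3|y|^2+(|\partial\psi|^2-\square\psi)|\eta|^2 .
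\end{equation}
On the other hand, $N\kappa=\ph(u+x)$ and $\ph^{-3}\re\langle\cX\kappa,\kappa\rangle=A-B+2H$. By \eqref{pt}, the real part of the integrand in \eqref{W1} is
\[
|u|^2+|x|^2+(A+B)-2(C+H).
\]
By \eqref{pt} and \eqref{ibp}, its integral is \eqref{E1}.

\emph{Proof of \eqref{W2}.} Take $z=Z$, viewed as a $\Lambda^{2,0}$-valued form, and $p=3$. The tensor $N^*Z$ is the symmetric part of the matrix with rows $(\nabla_{\bar2}Z_c)_c$ and $(-\nabla_{\bar1}Z_c)_c$. Hence
\[
|N^*Z|^2=\sum|\nabla_{\bar a}Z_c|^2-\tfrac12|t|^2 .
\]
We have $[\nabla_a,\nabla_{\bar b}]Z_c=-R_{a\bar bc\bar d}Z_d-\Ric_{a\bar b}Z_c$ and $\Ric_{a\bar a}=3\ph$. Put $\rho=\Ric_{a\bar c}\langle Z_c,Z_a\rangle$. Integrating by parts and commuting the derivatives, we find
\begin{align*}
\sum|\nabla_{\bar a}Z_c|^2&\simeq_3\sum|\nabla_aZ_c|^2+\rho+3\ph|Z|^2+3(A-B),\\
\langle\nabla_aZ_c,\nabla_cZ_a\rangle&\simeq_3|t|^2-2\rho-3C+3\re\langle t,y\rangle .
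\end{align*}
Since $\sum|\nabla_aZ_c|^2=|u|^2+\langle\nabla_aZ_c,\nabla_cZ_a\rangle$, this gives
\[
|N^*Z|^2\simeq_3|u|^2+\tfrac12|t|^2-\rho+3\ph|Z|^2+3(A-B)-3C+3\re\langle t,y\rangle .
\]
We subtract $\ph^{-1}\re\langle\cX Z,Z\rangle=A-B+H+\ph^{-1}\square\ph\,|Z|^2$, and eliminate $\rho+2H$ by \eqref{einstein}. The result is
\begin{multline*}
|u|^2+\tfrac12|t|^2+3\re\langle t,y\rangle+\big(\tfrac32\ph-2\ph^{-1}\square\ph\big)|Z|^2\\
+4(A-C)-2(A+B)+(C+H).
\end{multline*}
By \eqref{pt} and \eqref{ibp}, we have $-2(A+B)\simeq_3 2\ph^{-1}\square\ph\,|Z|^2+4|x|^2+4|y|^2$ and $C+H\simeq_3-\re\langle t,y\rangle-2|y|^2$. Hence
\[
|N^*Z|^2-\ph^{-1}\re\langle\cX Z,Z\rangle\simeq_3|u+2x|^2+\tfrac12|t+2y|^2+\tfrac32\ph|Z|^2 ,
\]
which proves \eqref{W2}.
\end{proof}

\begin{thm}\label{upper}
Let $h\neq0$ be a TT tensor satisfying \eqref{perp}. Then $Q(h)\ge0$. If $g$ is not K\"ahler, then $Q(h)>0$.
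\end{thm}

\begin{proof}
By Hodge theory, there is a $1$-form $\alpha$ as in Lemma \ref{moser}. So $h$ is the TT part of an anti-invariant tensor $h'=\ph^{-2}(\kappa+\bar\kappa)$, and $Q(h)\geq\cE(h')$ by Lemma \ref{compare}. If $g$ is K\"ahler, then $\ph$ is constant, $\cX=0$, and \eqref{W1} gives $\cE(h')\ge0$. Suppose now that $g$ is not K\"ahler.

\emph{Step 1: $\ker N=\im\cD$.} By LeBrun \cite{LeB12}, $(M,J)$ is the blowup of $\mathbb{CP}^2$ at one or two distinct points. Hence $H^1(M,T^{1,0}M)=0$ and $H^{0,1}(M)=0$. If $N\kappa=0$, then $\bar\kappa$ is a $\bar\partial$-closed $T^{1,0}M$-valued $(0,1)$-form. So $\kappa_{ab}=\nabla_az_b$ for some $(1,0)$-form $z$. The symmetry of $\kappa$ gives $\partial z=0$, so $z=\partial v$ and $\kappa=\cD v$.

\emph{Step 2: choice of gauge.} The flow of $X$ is dense in a torus of holomorphic isometries. We expand all sections in Fourier series for this torus. On each Fourier component, $\cX$ acts by a real number, which we call its \emph{weight}. (The same splitting appears in Calabi's work \cite{Cal}.) Since $\cD$ has injective symbol, we can write
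\[
\kappa=\cD v+\kappa',\qquad\kappa'\perp\im\cD\ \text{ in }L^2(\ph^{-3}dv_{\tg}),
\]
with $v$ smooth. Split $v=v_-+v_0+v_+$ according to the sign of the weights.

For a real function $q$ and $V=J\nabla q$, the tensor $\mathcal L_V\tg$ is anti-invariant with $(2,0)$ part $-2i\cD q$, and $\ph^{-2}\mathcal L_V\tg$ is the trace-free part of $\mathcal L_Vg$. We may therefore add any purely imaginary function to $v$ without changing the TT part of $h'$. We add $\overline{v_+}-v_+-i\operatorname{Im}v_0$. Conjugation reverses the weights, so we can now assume that $v_+=0$ and that $v_0$ is real.

\emph{Step 3: positivity.} The form \eqref{W1} is the sum of its values on the Fourier components of $\kappa$. A nonzero component of negative weight contributes positively. A component of weight zero contributes $\int\ph^{-2}|N\,\cdot\,|^2\geq0$.

Let $\kappa_m\ne0$ be a component of weight $m>0$. By Step 2 it is orthogonal to $\im\cD$. The operator $N\ph^3N^*$ is elliptic and selfadjoint, with kernel $\ker N^*$. So we can solve $N\ph^3N^*Z=N\kappa_m$ with $Z$ of weight $m$. The tensor $\kappa_m-\ph^3N^*Z$ lies in $\ker N$ and is orthogonal to $\im\cD$, so it vanishes by Step 1. Put $e=\int\ph^{-3}|\kappa_m|^2$. Then
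\[
e=\int\langle N\kappa_m,Z\rangle=\int\ph^3|N^*Z|^2>m\int\ph^2|Z|^2
\]
by \eqref{W2}. The Cauchy-Schwarz inequality gives
\[
e^2\le\int\ph^{-2}|N\kappa_m|^2\int\ph^2|Z|^2<\frac em\int\ph^{-2}|N\kappa_m|^2 .
\]
So $\kappa_m$ also contributes positively to \eqref{W1}, and $Q(h)\ge\cE(h')\ge0$.

\emph{Step 4: equality.} Suppose that $Q(h)=0$. By Step 3, $\kappa$ has weight zero and $N\kappa=0$, so $\kappa=\cD v_0$ with $v_0$ real. By Lemma \ref{compare}, $\delta^g\delta^gh'=0$. Since $\ph_{ab}=0$, the $(2,0)$ part of $\nabla^gd(v_0/\ph)$ is $\ph^{-1}\cD v_0$. Therefore
\[
0=\int\big\langle h',\nabla^gd(v_0/\ph)\big\rangle_g\,dv_g=2\int\ph^{-3}|\cD v_0|^2 .
\]
Thus $h'=0$ and $h=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $b=b_2^-(M)=\dim\cH^-$. By \eqref{PT} and \eqref{BO}, the form $\cP$ is negative definite on the $b$-dimensional space of the tensors $h_\beta$. By Lemma \ref{compare}, their TT parts span a $b$-dimensional space on which $Q+\frac\lambda3\|\cdot\|^2$ is negative definite. So $L$ has at least $b$ eigenvalues smaller than $-\frac\lambda3$ on TT tensors.

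Condition \eqref{perp} has codimension at most $b$. By Theorem \ref{upper}, $L$ has at most $b$ negative eigenvalues, and at most $b$ nonpositive eigenvalues if $g$ is not K\"ahler. The result follows from $\Delta_L=2L+2\lambda$.
\end{proof}

\begin{cor}\label{weyl}
The conformal classes of the Page and Chen-LeBrun-Weber metrics are strict local minima of $\int|W_+|^2+|W_-|^2$, modulo diffeomorphisms.
\end{cor}

\begin{proof}
At an Einstein metric, the Jacobi operator of this functional on TT tensors is a positive multiple of $(\Delta_L-2\lambda)(\Delta_L-\frac43\lambda)$. Its positivity implies strict local minimality. For both facts see Gursky-Viaclovsky \cite{GV}. The operator is positive by Theorem \ref{main}.
\end{proof}

LeBrun \cite{LeB15} proved a global minimizing property of these metrics among toric conformal classes of symplectic type. The corollary is local, but requires no symmetry.

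\section{Index of conformally K\"ahler ALF Ricci-flat metrics}\label{s3}

We use the same notion of ALF metric as \cite{BG,BO}.

\begin{defn}
A complete manifold $(M^4,g)$ is \emph{ALF} if it has a single end $(r_0,\infty)\times\Sigma$, with $\Sigma$ a finite quotient of $\mathbb S^3$ or $\mathbb S^1\times\mathbb S^2$, on which
\[
g=dr^2+r^2\gamma+\nu^2+k,\qquad|\nabla^jk|=O(r^{-1-j})\quad(j\ge0).
\]
Here $\Sigma$ carries a $1$-form $\nu$ and a vector field $\xi$ with $\nu(\xi)=1$ and $\xi\lrcorner\, d\nu=0$, and $\gamma$ is a $\xi$-invariant transverse metric of curvature $+1$.
\end{defn}

Let $(M,g)$ be as in Theorem \ref{main} (2). Norms and derivatives now refer to $g$ again. The volume growth is cubic, and $|\nabla^jR|=O(r^{-3-j})$. In particular $\ph\le C/r$. The Yamabe equation is
\begin{equation}\label{yam}
\Delta\ph=\ph^4 .
\end{equation}
Comparing $\ph$ with $r^{-1}+r^{-3/2}$, which is subharmonic for large $r$, we get $\ph\geq c/r$. Since $\ph^3$ is a constant multiple of $|W|$, it follows that
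\begin{equation}\label{asym}
c/r\le\ph\le C/r,\qquad|\nabla^j\ph|=O(r^{-1-j}).
\end{equation}
Consequently $\tg$ is complete, and $X=-J\nabla(1/\ph)$ satisfies $|X|=O(1)$ and $|\nabla X|=O(r^{-1})$. Kostant's formula gives $|\nabla^2X|=O(r^{-3})$. Integrating from infinity, we obtain $|\nabla X|=O(r^{-2})$.

We first count the harmonic forms. When the orbits of $\xi$ are closed, $L^2$ cohomology is computed in \cite{HHM}. The following argument does not need this assumption. It uses the maximum principle for potentials of Ernst type, which also appears in \cite{Oz1}.

\begin{prop}\label{betti}
The natural map $\cH^-\to H^2(M,\mathbb R)$ is an isomorphism.
\end{prop}

\begin{proof}
\emph{Surjectivity.} Suppose that $H^2(\Sigma,\mathbb R)\ne0$. Then it has dimension one, and $(\Sigma,\gamma+\nu^2)$ has a harmonic $1$-form $\zeta\neq0$. As $\xi$ is a Killing field, $\zeta$ is invariant and $\zeta(\xi)$ is constant. This constant is not zero. Otherwise $\zeta$ would descend to a harmonic form on the local quotients, which have curvature $+1$, contradicting the Bochner formula at a maximum of $|\zeta|$. So the area form of $\gamma$ has nonzero pairing with $\zeta$, and generates $H^2(\Sigma,\mathbb R)$. On the end, its norm is $O(r^{-2})$.

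Hence, whether or not $H^2(\Sigma,\mathbb R)$ vanishes, every class in $H^2(M,\mathbb R)$ has a closed $L^2$ representative. Projecting to $\cH^+\oplus\cH^-$ changes this representative by an $L^2$ limit of exact forms, so does not change its class.

For the complete metric $\tg$, the curvature term $\frac13\Scal-2W_+$ in the Weitzenb\"ock formula on $\Lambda_+$ has eigenvalues $(0,3\ph,3\ph)$. It follows that $\cH^+=\mathbb R\tom$. The form $dX^\flat$ is closed, coclosed and $L^2$. It has type $(1,1)$, because $X^\flat=-Jd(1/\ph)$. The Yamabe equation for $\tg$ reads $\Delta^{\tg}(1/\ph)=-1$, so $d_+X^\flat$ is a nonzero multiple of $\tom$. Thus $\tom$ is cohomologous to a multiple of $d_-X^\flat\in\cH^-$, and surjectivity follows.

\emph{Injectivity.} Let $\beta\in\cH^-$ be exact. We have $\Delta|\beta|\le Cr^{-3}|\beta|$, so the mean value inequality on balls of radius $r/2$ gives $|\beta|=O(r^{-3/2})$. Let $\Phi_s$ be the flow of $X$. Since $X$ is bounded, $\Phi_s^*\beta-\beta$ is the differential of an $L^2$ form. It also lies in $\cH^-$, so it vanishes.

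The flow preserves $\ph$, so its closure in the isometry group is compact. By averaging, we can write $\beta=da$ with $a$ invariant. The function $\mu=a(X)$ satisfies $d\mu=-X\lrcorner\,\beta$ and vanishes at the zeros of $X$. Where $X\neq0$, the anti-selfdual form $\beta$ is a linear function of $d\mu$. So $\Delta\mu=\nabla_jX_i\,\beta_{ij}$ takes the form $\langle V,d\mu\rangle$ with $V$ smooth. By the maximum principle,
\[
\max_{\{\ph\ge\epsilon\}}|\mu|=\max_{\{\ph=\epsilon\}}|\mu| .
\]

Let $\epsilon$ be a small regular value of $\ph$. Along $\{\ph=\epsilon\}$, the field $X$ is tangent and nonzero, and $X\lrcorner\,\tom=-d\ph$ restricts to zero. Since $\beta\wedge\tom=0$, we obtain
\[
0=\int_{\{\ph=\epsilon\}}a\wedge\tom=\int_{\{\ph=\epsilon\}}\mu\,|X|^{-2}X^\flat\wedge\tom .
\]
The form $X^\flat\wedge\tom$ is a volume form of constant sign on this level set, because $JX$ is an outward normal. Hence $\min\mu\le0\le\max\mu$ there. By \eqref{asym}, the level set lies in a connected annulus of diameter $O(\epsilon^{-1})$, on which $|d\mu|=O(\epsilon^{3/2})$. So $\max_{\{\ph\ge\epsilon\}}|\mu|=O(\epsilon^{1/2})$. Letting $\epsilon\to0$ gives $\mu=0$, hence $X\lrcorner\,\beta=0$ and $\beta=0$.
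\end{proof}

The upper bound on the index rests on the next statement.

\begin{prop}\label{alfpos}
If $h$ is trace-free, compactly supported and satisfies \eqref{perp}, then $\cP(h)\ge0$.
\end{prop}

\begin{proof}
We first construct the form $\alpha$ of Lemma \ref{moser}. On an exhaustion of $M$ by smooth bounded domains, solve $\Delta\alpha_j=4\delta\sigma_h$ with $\alpha_j=0$ on the boundary. This is possible because $\Delta=\nabla^*\nabla$ on $1$-forms. By Kato's inequality and \eqref{yam},
\[
\Delta|\alpha_j|\le4|\delta\sigma_h|\le C\Delta\ph,
\]
so $|\alpha_j|\le C\ph$. Then $\|\nabla\alpha_j\|^2=4\int\langle\delta\sigma_h,\alpha_j\rangle$ is bounded. A subsequence converges locally smoothly to a solution $\alpha$ with $|\alpha|\le C\ph$, and $\nabla\alpha_j\to\nabla\alpha$ weakly in $L^2$.

The function $\delta\alpha$ is harmonic and $L^2$, so it vanishes. Since $\delta d_-\alpha=\frac12\delta d\alpha$, the form $2\sigma_h-d_-\alpha$ is coclosed, so it lies in $\cH^-$. It is also orthogonal to $\cH^-$, because $\sigma_h$ and all the $d_-\alpha_j$ are. Hence $d_-\alpha=2\sigma_h$.

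Lemma \ref{moser} now provides $\theta$ with $\pi(h-\nabla\theta)=0$ and $|\theta|=\ph^{-2}|\alpha|=O(r)$. Take $R$ large and let $\chi$ be a cutoff function, equal to $1$ for $r\le R$ and to $0$ for $r\ge R^2$, with $|d\chi|\le C/(r\log R)$. Then $\pi(h-\nabla(\chi\theta))=-\pi(d\chi\otimes\theta)$. Applying \eqref{star} to $h$ and $\chi\theta$, and using \eqref{onepos}, we get
\[
\cP(h)\ge-\int_M\ph^3|d\chi|^2|\theta|^2\ge-\frac{C}{(\log R)^2}\int_R^{R^2}\frac{dr}r=-\frac C{\log R}.
\]
Let $R\to\infty$.
\end{proof}

It remains to relate $\cP$ to the spectrum of $L$, acting on all trace-free symmetric $L^2$ tensors. The curvature tends to zero at infinity, so the negative spectrum of $L$ is discrete. Let $E$ be the closed span of the corresponding eigentensors. We have $\delta L=\frac12\nabla^*\nabla\delta$ and $\nabla^*\nabla\geq0$, so these eigentensors are divergence-free. Thus $\ind(g)=\dim E$, and $Q\ge0$ on $E^\perp$.

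\begin{lem}\label{PE}
If $h$ is trace-free, compactly supported and orthogonal to $E$, then $\cP(h)\ge0$.
\end{lem}

\begin{proof}
For a compactly supported $1$-form $\alpha$, the tensor $h-\delta_0^*\alpha$ is orthogonal to $E$. By \eqref{comm}, and since $\langle\Delta\alpha,d\delta\alpha\rangle_{L^2}=\|d\delta\alpha\|^2\le\|\Delta\alpha\|^2$,
\[
0\le Q(h-\delta_0^*\alpha)\le Q(h)-\langle\delta h,\Delta\alpha\rangle_{L^2}+\tfrac38\|\Delta\alpha\|^2 .
\]
An $L^2$ harmonic $1$-form on $M$ is parallel, hence zero. So the forms $\Delta\alpha$ are dense in $L^2$. Letting $\Delta\alpha\to\frac43\delta h$ gives $0\le Q(h)-\frac23\|\delta h\|^2=\cP(h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
By Proposition \ref{betti}, $b:=\dim\cH^-=b_2(M)$.

Suppose that $\dim E>b$. By approximation, $Q$ is negative definite on a $(b+1)$-dimensional space of compactly supported trace-free tensors. Some nonzero element $h$ of this space satisfies \eqref{perp}. Then $\cP(h)\le Q(h)<0$, contradicting Proposition \ref{alfpos}.

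Conversely, let $\chi_R$ be equal to $1$ for $r\le R$ and to $0$ for $r\geq 2R$, with $|d\chi_R|\le C/R$. For $\beta\in\cH^-$ we have $|h_\beta|\le Cr|\beta|$ on the end. By \eqref{BO}, $T(\chi_Rh_\beta)$ is supported in $\{R\le r\le2R\}$ and is bounded there by $C|\beta|$. Therefore
\[
\lim_{R\to\infty}\cP(\chi_Rh_\beta)=-\int_M\ph^3|h_\beta|^2 .
\]
So for large $R$, the form $\cP$ is negative definite on the $b$-dimensional space of the tensors $\chi_Rh_\beta$. By Lemma \ref{PE}, this space meets $E^\perp$ only at $0$. Hence $\dim E\ge b$.
\end{proof}

\begin{exa}
The Kerr metrics live on $\mathbb R^2\times\mathbb S^2$ and the Taub-bolt metric on the complement of a point in $\mathbb{CP}^2$, so they have index $1$. The Chen-Teo metrics live on the complement of a circle in $\mathbb{CP}^2$, so they have index $2$. The Taub-NUT metric on $\mathbb R^4$, oriented so that $W_+\neq0$, has index $0$, as it must since it is hyperK\"ahler for the other orientation. See \cite{BG,Li} for the classification of conformally K\"ahler ALF instantons. Our proof does not use it.
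\end{exa}

\begin{thebibliography}{99}

\bibitem{AA} L. Andersson and B. Araneda, \emph{Infinitesimal rigidity of Hermitian gravitational instantons}, arXiv:2601.17206.

\bibitem{AAD} L. Andersson, B. Araneda and M. Dahl, \emph{Mode stability of Hermitian instantons}, arXiv:2410.21210.

\bibitem{AM} V. Apostolov and G. Maschler, \emph{Conformally K\"ahler, Einstein-Maxwell geometry}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Bes} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BG} O. Biquard and P. Gauduchon, \emph{On toric Hermitian ALF gravitational instantons}, Comm. Math. Phys. 399 (2023).

\bibitem{BO} O. Biquard and T. Ozuch, \emph{Instability of conformally K\"ahler, Einstein metrics}, arXiv:2310.10109.

\bibitem{Cal} E. Calabi, \emph{Extremal K\"ahler metrics II}, in Differential geometry and complex analysis, Springer, 1985.

\bibitem{Del} E. Delay, work on a conformally covariant Laplacian on trace-free symmetric $2$-tensors (2024), as cited in \cite{BO}.

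\bibitem{Der} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).

\bibitem{FKS} J. Fine, K. Krasnov and M. Singer, \emph{Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition}, Math. Ann. 379 (2021).

\bibitem{FS} A. Fujiki and G. Schumacher, \emph{The moduli space of extremal compact K\"ahler manifolds and generalized Weil-Petersson metrics}, Publ. RIMS 26 (1990).

\bibitem{GPY} D. Gross, M. Perry and L. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D 25 (1982).

\bibitem{GV} M. Gursky and J. Viaclovsky, \emph{Rigidity and stability of Einstein metrics for quadratic curvature functionals}, J. Reine Angew. Math. 700 (2015); arXiv:1105.4648.

\bibitem{HHM} T. Hausel, E. Hunsicker and R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. 122 (2004).

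\bibitem{HKSW} R. Hennigar, H. Kunduri, K. Sievers and Y. Wang, \emph{Spectrum of the Laplacian on the Page metric}, arXiv:2412.19879.

\bibitem{LeB12} C. LeBrun, \emph{On Einstein, Hermitian 4-manifolds}, J. Differential Geom. 90 (2012).

\bibitem{LeB15} C. LeBrun, \emph{Weyl curvature, del Pezzo surfaces, and almost-K\"ahler geometry}, arXiv:1310.0848.

\bibitem{Li} M. Li, \emph{Classification results for conformally K\"ahler gravitational instantons}, arXiv:2310.13197.

\bibitem{LS} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{Oz1} T. Ozuch, \emph{Stability of gravitational instantons with a bounded Killing vector field}, arXiv:2608.31008.

\bibitem{Oz2} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{ST} X. Shi and G. Turiaci, \emph{The phase of the gravitational path integral}, arXiv:2504.00900.

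\end{thebibliography}

\end{document}
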